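# Stability and insensitive large deviations for bandwidth-sharing networks with arbitrary job sizes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that subcritical bandwidth-sharing networks are stable under every weighted α-fair policy, and under weighted max–min fairness, for all job size distributions with finite mean. For proportional fairness with Poisson arrivals, we then show that the stationary distribution satisfies $\log\pi(n)=-L(n)+o(|n|)$. The function $L$ is explicit and depends on the size distributions only through their means. The proof adapts Puhalskii's time-reversal description of large queues in Jackson networks.

## 1. Introduction

### The model

Jobs of classes $r=1,\dots,R$ arrive in independent renewal processes. Interarrival times are positive, with mean $1/\lambda_r<\infty$. Sizes are independent of each other and of the arrivals. Class $r$ sizes have law $G_r$ on $(0,\infty)$, tail $\bar G_r$ and mean $\bar s_r<\infty$. Put $\rho_r=\lambda_r\bar s_r$ and $\lambda=\sum_r\lambda_r$, and write $|\cdot|$ for the $\ell^1$ norm.

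The capacity region $\mathcal C\subset\mathbb R_+^R$ is compact, convex and closed under decreasing coordinates. We assume throughout that the network is **subcritical**:
$$\kappa^2\rho\in\mathcal C\quad\text{for some }\kappa>1 .$$

When the vector of job counts is $n$, class $r$ receives capacity $\Lambda_r(n)$, shared equally among its jobs. Here $\Lambda(n)\in\mathcal C$, and $\Lambda_r(n)=0$ if $n_r=0$. We consider two families of policies.

* **Utility policies.** $\Lambda(n)$ maximizes $\sum_{n_r>0}n_rU_r(\Lambda_r/n_r)$. Each $U_r$ is increasing, strictly concave and $C^1$ on $(0,\infty)$. The function $g_r(z)=U_r'(1/z)$ satisfies $g_r(z)\to\infty$ and $g_r(z+1)/g_r(z)\to1$ as $z\to\infty$. *Weighted α-fairness* is the case $g_r(z)=w_rz^\alpha$, with $\alpha,w_r>0$. *Proportional fairness* is the case $U_r=\log$.
* **Weighted max–min fairness.** $\Lambda(n)$ is any maximizer of $\min_{n_r>0}\Lambda_r/(w_rn_r)$.

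In all cases $\Lambda_r(n)>0$ when $n_r>0$. Put $p_r(n)=n_r/\Lambda_r(n)$, with $p_r(n)=0$ if $n_r=0$. Each class $r$ job is served at speed $1/p_r(n)$.

The Markov state $X(t)$ lists the residual sizes and the residual interarrival times. The latter are omitted when arrivals are Poisson.

### Previous results

**Stability.** For exponential sizes, stability was proved by de Veciana, Lee and Konstantopoulos [4] and by Bonald and Massoulié [1]. The conjecture that it holds for general sizes is the subject of Walton and Mandjes [12]. The strongest results known to me are these.

* Massoulié [9] treated proportional fairness with phase-type sizes.
* Bramson [3] treated weighted max–min fairness when sizes have $2+\delta$ moments.
* Paganini, Tang, Ferragut and Andrew [10] proved stability of the α-fair *fluid model* of Gromoll and Williams [6]. Fu and Williams [5] removed smoothness assumptions from that argument. For the stochastic network, [10] obtains stability under a light-tail restriction.

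**Large deviations.** Define
$$L(x)=\max_{v\in\mathcal C}\sum_r x_r\log(v_r/\rho_r),\qquad x\in\mathbb R_+^R .$$
Massoulié [9] showed that $L$ is the rate function of two insensitive policies. He conjectured that it is also the rate function of proportional fairness, which in general is neither reversible nor insensitive.

Jonckheere and López [7] established the conjectured asymptotics for exponential sizes. For general sizes, where they call the property "relaxed robustness", they treated only *monotone* networks. These are the networks in which adding a job never speeds up another job.

### New results

Let $B_\ell$ be the set of states with at most $\ell$ jobs in which all residual sizes and residual interarrival times are at most $\ell$.

**Theorem 1.** *Consider any of the policies above, with arbitrary size distributions of finite mean.*

*(a) For every $\epsilon>0$ there is $\ell$ such that, from every initial state,*
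$$\liminf_{T\to\infty}\frac1T\int_0^TP(X(t)\in B_\ell)\,dt\ge1-\epsilon .$$

*(b) If the interarrival distributions are unbounded and spread out, as for Poisson arrivals, then $X$ is positive Harris recurrent. Under weighted α-fairness, $E|n|^\alpha<\infty$ in stationarity.*

The conditions in (b) are the usual irreducibility conditions, as in [3].

**Theorem 2.** *Consider proportional fairness with Poisson arrivals and arbitrary size distributions of finite mean. The stationary distribution $\pi$ of the job counts satisfies*
$$\log\pi(n)=-L(n)+o(|n|)\qquad\text{as }|n|\to\infty\text{ in }\mathbb Z_+^R .$$

The function $L$ is continuous, homogeneous of degree one and comparable to $|x|$ [9, Lemma 3]. Theorem 2 therefore gives the full large deviation principle for $n/N$, with rate function $L$. It requires no monotonicity, and it covers deterministic sizes as well as sizes of infinite variance.

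### Method

Puhalskii [11] showed that the cheapest way to build large queues in a Jackson network is the time reversal of a draining path of the dual network. He certifies optimality with momenta that depend on the face of the orthant, but whose integral along a path depends only on its endpoint. The optimal path spends time only on faces that he calls *essential*.

We carry out this scheme directly on the stochastic paths. Section 4 constructs the face-dependent certificate, and Section 5 gives an exact reversal identity. Section 6 bounds the weight of draining paths by separating essential from inessential faces.

Both halves of the proof use the stability theory of Section 2. The Lyapunov function there is a version, for general convex functions, of the one in [10]. We apply it without passing to a fluid limit.

## 2. Proof of Theorem 1

**Proposition 3.** *Let $\Lambda$ be any allocation with $\Lambda_r(n)>0$ exactly when $n_r>0$. Let $f_r$ be increasing convex $C^1$ functions on $[0,\infty)$, with $f_r(0)=0$ and $f_r'(z+1)/f_r'(z)\to1$. Suppose that, for some $\kappa>1$,*
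$$F(n):=\sum_{r:n_r>0}\frac{f_r(n_r)-f_r(\kappa\rho_rp_r(n))}{p_r(n)}\longrightarrow\infty\quad\text{as }|n|\to\infty .$$
*Then Theorem 1(a) holds. Under the conditions of Theorem 1(b), $X$ is positive Harris recurrent and $F(n)$ has finite stationary mean.*

*Proof.* Fix $\beta\in(1/\kappa,1)$. Let $Z_r(\sigma)$ be the number of class $r$ jobs with residual size greater than $\sigma$. Set
$$h_r(\sigma)=1-\frac{\beta}{\bar s_r}\int_0^\sigma\bar G_r\in[1-\beta,1],\qquad z_r=Z_r/h_r,$$
$$V_r=\int_0^\infty h_rf_r(z_r)\,d\sigma,\qquad A_r=\int_0^\infty\bar G_rf_r'(z_r)\,d\sigma .$$
The expectations below are finite, because $f_r'$ grows subexponentially and renewal counts have an exponential moment.

*Service.* Between class $r$ arrivals, $Z_r$ is translated to the left at speed $1/p_r$. So $A_r$ is nonincreasing, $V_r$ is absolutely continuous, and for $n_r>0$,
$$p_r\dot V_r=-f_r(Z_r(0))+\frac\beta{\bar s_r}\int_0^\infty\bar G_r\,\big[f_r(z_r)-z_rf_r'(z_r)\big]\,d\sigma .$$
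By convexity, $f(z)-zf'(z)\le f(y)-yf'(z)$. Taking $y=\kappa\rho_rp_r$ gives
$$\dot V_r\le\frac{f_r(\kappa\rho_rp_r)-f_r(Z_r(0))}{p_r}-\beta\kappa\lambda_rA_r .\tag{1}$$
If $n_r=0$, then $\dot V_r=0$ and $A_r$ equals the constant $\bar s_rf_r'(0)$.

*Arrivals.* For every $\epsilon>0$ we have $f_r'(z+(1-\beta)^{-1})\le(1+\epsilon)f_r'(z)+C_\epsilon$. Let $A_r^-$ be the value of $A_r$ just before a class $r$ arrival. Then both the new value of $A_r$ and the conditional mean jump of $V_r$ are at most $(1+\epsilon)A_r^-+C_\epsilon'$.

Let $\xi_r(t)$ be the residual interarrival time. Let $\mu_K$ be the mean of an interarrival time truncated at $K$. Between class $r$ arrivals, the nonnegative process $(K-\xi_r)^+A_r$ grows at rate at most $A_r$. Its conditional mean jump at such an arrival is at most
$$(K-\mu_K)\big((1+\epsilon)A_r^-+C_\epsilon'\big)-KA_r^-\le-(\mu_K-K\epsilon)A_r^-+KC_\epsilon' .$$
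Summing over the class $r$ arrivals in $(0,T]$, we get
$$(\mu_K-K\epsilon)\,E\sum A_r^-\le E\int_0^TA_r\,dt+CT+C_{X(0)},$$
where $C$ does not depend on the initial state.

Since $\mu_K\to1/\lambda_r$, we can choose $K$ and then $\epsilon$ so that $1+\epsilon\le\beta\kappa\lambda_r(\mu_K-K\epsilon)$. The last term of (1) then absorbs the jumps of $V_r$. As $V_r\ge0$, we conclude that
$$\limsup_{T\to\infty}\frac1T\int_0^TEF(n(t))\,dt\le C.\tag{2}$$

*Tightness.* By (2), the mean long-run fraction of time with $|n|>\ell_0$ is small when $\ell_0$ is large. On $\{|n|\le\ell_0\}$, all speeds exceed some $c>0$. A job of size $s$ therefore spends time at most $(s-\ell)^+/c$ in this set with residual size above $\ell$. So the mean long-run fraction of time with $|n|\le\ell_0$ and some residual size above $\ell$ is at most
$$c^{-1}\sum_r\lambda_r\int(s-\ell)^+G_r(ds).$$
This tends to $0$ as $\ell\to\infty$. The same argument, with speed one, applies to the residual interarrival times. This proves (a).

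*Recurrence.* Take $\ell$ from (a) with $\epsilon=1/2$. For unbounded, spread-out interarrival times, the closed set $B_\ell$ is small: $P^{t_0}(X,\cdot)\ge\nu$ on $B_\ell$, for some $t_0$ and some nonzero measure $\nu$. This is the standard argument of [2, Proposition 4.7] and [3, §2]. It uses only that speeds are bounded below when the counts are bounded.

By (a), $B_\ell$ is hit from every state with probability at least $1/2$, and hence with probability one. A process that almost surely hits a closed small set from every state is Harris recurrent. This is the Meyn–Tweedie criterion; see [3, Theorem 2.1(a)].

The σ-finite invariant measure $\Pi$ is finite on the small set $B_\ell$. Invariance, (a) and Fatou's lemma show that the total mass of $\Pi$ is at most $2\Pi(B_\ell)$. So $X$ is positive Harris recurrent. Finally, (2) and the ergodic theorem show that $F$ has finite stationary mean. ∎

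*Proof of Theorem 1.* For a utility policy, take $f_r'(z)=g_r(z/(\kappa\rho_r))$. The first-order optimality condition is
$$\sum_{n_r>0}g_r(p_r)(v_r-\Lambda_r)\le0\qquad(v\in\mathcal C).\tag{3}$$
Convexity of $f_r$, followed by (3) with $v=\kappa^2\rho$, gives
$$F(n)\ge\sum_{n_r>0}g_r(p_r)(\Lambda_r-\kappa\rho_r)\ge(\kappa^2-\kappa)\sum_{n_r>0}\rho_rg_r(p_r).$$
Since $\mathcal C$ is bounded, $p_r\ge cn_r$. Thus $F\to\infty$, and $F(n)\ge c|n|^\alpha$ in the α-fair case.

For weighted max–min fairness, put $Q=\max_rw_rn_r/\rho_r$. Comparison with the allocation $\kappa^2\rho$ gives $w_rp_r\le Q/\kappa^2$ for all $r$. With $f_r(z)=w_r^{-1}(w_rz/\rho_r)^{\alpha+1}$ we obtain
$$F(n)\ge(\kappa^2-R\kappa^{1-\alpha})Q^\alpha .$$
The coefficient is positive for large $\alpha$. ∎

## 3. Estimates for proportional fairness

From now on, arrivals are Poisson and the policy is proportional fairness. Unless stated otherwise, $c$ and $C$ are positive constants that depend only on the network.

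Condition (3) becomes
$$\sum_rp_r(x)v_r\le|x|\qquad(v\in\mathcal C).\tag{4}$$
With $a=2\log\kappa$, we have
$$cx_r\le p_r(x)\le C|x|,\qquad a|x|\le L(x)\le C|x| .$$

**Lemma 4.** *Let $x,y\in\mathbb Z_+^R$.*

*(i) If $x_r,y_r>0$ for all $r\in H$, then*
$$\sum_{r\in H}y_r\log\frac{p_r(y)}{p_r(x)}\ge\sum_{r\in H}y_r-|x|.$$

*(ii) If $x_r,y_r>0$, then*
$$\min(x_r,y_r)\,\log^2\frac{\Lambda_r(y)}{\Lambda_r(x)}\le|x_r-y_r|+\sum_{s\ne r}(\sqrt{x_s}-\sqrt{y_s})^2\le|x-y| .$$

*(iii) If $x$ and $y$ agree outside $J$, then $\sum_{r\in J}p_r(x)\Lambda_r(y)\le|x_J|+|y_J|$.*

*(iv) If $x_r>0$, then $\chi_r(x):=\log(\Lambda_r(x)/\rho_r)-L(x)+L(x-e_r)$ lies in $[0,1/x_r]$.*

Part (iv) is due to Massoulié [9].

*Proof.* (i) Each summand on the left is at least $y_r-p_r(x)\Lambda_r(y)$. Apply (4).

(ii) and (iii). Two applications of (4) give
$$\sum_s\big[p_s(x)\Lambda_s(y)+p_s(y)\Lambda_s(x)\big]\le|x|+|y| .$$
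The $s$-th bracket is at least $2\sqrt{x_sy_s}$. Using this for $s\notin J$ proves (iii). For (ii), use it for $s\neq r$. With $z=\Lambda_r(y)/\Lambda_r(x)$, the $r$-th bracket is at least $\min(x_r,y_r)(z+1/z)$, and $z+1/z\ge2+\log^2z$.

(iv) Put $y=x-e_r$. Then $\chi_r(x)=\sum_{y_s>0}y_s\log(\Lambda_s(y)/\Lambda_s(x))$, which is nonnegative by optimality of $\Lambda(y)$. By (i) it is at most $1+(x_r-1)\log(1-1/x_r)\le1/x_r$, where $0\log0=0$. ∎

We also need a truncated form of the Lyapunov inequality. Fix $M\ge1$, and let $b(t)$ be the number of jobs present whose original size exceeds $M$. Let $Z_r$ now count only the other jobs. Take $f_r(z)=z^2/(2\kappa\rho_r)$ and $V=\sum_rV_r$.

A class $r$ arrival of size $s\le M$ raises $V$ by
$$\int_0^s\frac{Z_r(\sigma)+1/2}{\kappa\rho_rh_r(\sigma)}\,d\sigma\le CM(|n|+1).\tag{5}$$
Let $\mathcal M$ be the compensated sum of these jumps. The compensator grows at rate at most $\sum_r\lambda_rA_r+C$. By convexity, the fraction in (1) is at most $\kappa\rho_rp_r-Z_r(0)$. Put $\delta=1-1/\kappa$. Then (4) gives, pathwise,
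$$dV\le(-\delta|n|+b+C)\,dt+d\mathcal M,\qquad 0\le V\le CM|n|^2 .\tag{6}$$
The constants do not depend on $M$.

## 4. The upper bound

### A finite-horizon estimate

**Proposition 5.** *There is a constant $C_*$ such that, for each fixed $K$, as $N\to\infty$,*
$$P\Big(\exists\,t\le KN:\ n(t)=n,\ \sup_{[0,t]}|n(\cdot)|\le N\Big)\le\exp\big(-L(n)+C_*\sqrt{kN}+o(N)\big).$$
*The bound is uniform over $|n|\le N$ and over all initial states with $k\le N$ jobs, whatever their residual sizes.*

*Proof.* Call arrivals and departures *events*, and list simultaneous departures one at a time. By a Poisson tail bound, we may assume that at most $C_KN$ events occur by time $KN$.

Fix a path and a time $t$ as in the statement. Fix $\Gamma\ge2$; the $o(N)$ terms may depend on $K$ and $\Gamma$. We construct an exponential martingale that is large on this path, and then show that $e^{o(N)}$ martingales suffice for all paths.

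**Step 1: choosing a scale.** Put $\omega(v)=\min(v,v^{-1/2})$. The sum of $\omega(v/\tau)$ over all powers of two $\tau$ is bounded uniformly in $v\ge0$. Hence, for some power of two $\tau\in[N^{1/4},N^{1/2}]$, the sum of $\sum_r\omega(n_r/\tau)$ over the states following events is at most $C_KN/\log N$.

Cut the path after every $\tau$-th event, choosing the best of the $\tau$ possible offsets. Add cuts at $0$ and $t$. We get cuts at times $0=t_0\le\dots\le t_m=t$, with count vectors $x^0,\dots,x^m=n$, such that $m\le C_KN^{3/4}$ and
$$\tau\sum_{j=0}^m\sum_r\omega(x_r^j/\tau)=o(N).\tag{7}$$
*Block $j$* lies between cuts $j$ and $j+1$, and contains at most $\tau$ events. Jobs still present at time $t$ are said to leave in block $m$.

Call the index $j$ *heavy* for class $r$ if $x_r^j\ge\Gamma\tau$. A *run* is a maximal interval of heavy indices for a class. Let $H_j$ be the set of classes for which both $j-1$ and $j$ are heavy.

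If $r\notin H_j$, then $x_r^j\le(\Gamma+1)\tau$. If a run starts at $j>0$, then $x^j_r/\tau\in[\Gamma,\Gamma+1]$. So (7) gives
$$\sum_{j\ge1}\sum_{r\notin H_j}x_r^j=o(N),\qquad \tau\cdot\#\{\text{runs}\}=o(N).\tag{8}$$
If $j<m$ is heavy for $r$, Lemma 4(ii) shows that throughout block $j$, endpoints included,
$$\big|\log p_r-\log p_r(x^j)\big|\le C\omega(x_r^j/\tau)\le\epsilon:=C/\sqrt\Gamma .\tag{9}$$

**Step 2: the certificate.** Put $\gamma_r^j=p_r(x^j)$ for $j<m$, and $\gamma_r^m=n_r/\rho_r$. For $i\le j$, define
$$\psi_r^{ij}=\begin{cases}0,& i\text{ is not heavy for }r,\\ \log(\gamma_r^j/\gamma_r^i),& i\text{ and }j\text{ lie in the same run},\\ -\log\Gamma,&\text{otherwise.}\end{cases}$$
Let $S$ be the sum of $\psi_r^{ij}$ over the jobs arriving in $(0,t]$. Here $r$ is the job's class, and $i$ and $j$ are its arrival and departure blocks. We claim that
$$S\ge L(n)+|n|-C\sqrt{kN}-o(N).\tag{10}$$

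Consider
$$S^*=\sum_{j=1}^m\sum_{r\in H_j}x_r^j\log(\gamma_r^j/\gamma_r^{j-1}).$$
For $n_r>0$ we have $\gamma_r^m=p_r(n)\Lambda_r(n)/\rho_r$. Lemma 4(i) and (8) therefore give $S^*\ge L(n)+|n|-k-o(N)$.

Distribute $S^*$ among the jobs: for $r\in H_j$, each class $r$ job present at cut $j$ receives $\log(\gamma_r^j/\gamma_r^{j-1})$. A job whose arrival and departure blocks lie in one run receives exactly its $\psi_r^{ij}$. Any other job that receives something from a run $[j_0,j_1]$ is present at cut $j_0$ or at cut $j_1+1$. The difference $S^*-S$ thus has three sources.

* If $j_0=0$, each initial class $r$ job receives at most $\log(CN/x_r^0)$ from this run, by telescoping. The total is at most $C\sqrt{kN}$.
* Apart from these, each run has at most $(2\Gamma+1)\tau$ exceptional jobs. By (9), each receives at most $C+C\sum_{j=j_0}^{j_1}\omega(x_r^j/\tau)$ from the run. The total is $o(N)$, by (7) and (8).
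* At most $\Gamma\tau$ jobs per run fall under the third case in the definition of $\psi$. By (8), they account for $o(N)$.

This proves (10).

**Step 3: the compensator.** Let $u_r(\cdot)$ be a clock that starts at $0$ and runs at rate $1/p_r$ when $n_r>0$, and at rate $1$ otherwise. It is continuous and adapted, and on $[0,t]$ its rate lies in $[c/N,C]$. A job of size $s$ that arrives at clock value $u$ leaves at clock value $u+s$.

Put $I_r^j=[u_r(t_j),u_r(t_{j+1}))$ for $j<m$, and $I_r^m=[u_r(t),\infty)$. Set $\psi_r(u,v)=\psi_r^{ij}$ for $u\in I_r^i$ and $v\in I_r^j$. For any bounded measurable $\varphi=(\varphi_r)$, define
$$\mathcal S_t(\varphi)=\sum_{\text{arrivals in }(0,t]}\varphi_r(u,u+s),$$
$$\mathcal H_t(\varphi)=\sum_r\lambda_r\int_0^t\!\!\int\big(e^{\varphi_r(u_r(t'),\,u_r(t')+s)}-1\big)\,G_r(ds)\,dt' .$$

Blocks that are not heavy contribute nothing to $\mathcal H_t(\psi)$. Consider a run whose blocks with index below $m$ occupy real time $\Delta$ and the clock interval $[u',u'')$. Let $\gamma(u)=\gamma_r^j$ on $I_r^j$. By (9), $dt'/du$ is within a factor $e^{\epsilon}$ of $\gamma(u)$ on this interval. Hence
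$$\iint_{u+s<u''}e^{\psi_r}\,dt'\,G_r(ds)\le e^\epsilon\iint_{u'\le u,\ u+s<u''}\gamma(u+s)\,du\,G_r(ds)\le e^{2\epsilon}\Delta .$$
If the run does not contain $m$, the integral over $u+s\ge u''$ is at most $\Delta/\Gamma$. If it does contain $m$, that integral is at most $e^\epsilon\gamma_r^m\bar s_r=e^\epsilon n_r/\lambda_r$. Summing over runs gives
$$\mathcal H_t(\psi)\le|n|+C_KN/\sqrt\Gamma .\tag{11}$$

**Step 4: removing the dependence on the path.** For large $N$, $|\psi|\le2\log N$. Divide each clock axis into cells of length $N^{-4}$, and mark the cells that contain some $u_r(t_j)$. Let $\tilde\psi_r(u,v)=2\log N$ if $u$ or $v$ lies in a marked cell, and $\tilde\psi_r(u,v)=\psi_r(u,v)$ otherwise.

Outside the marked cells, the clock value of an event determines its block. Therefore $\mathcal S_t(\tilde\psi)\ge S$. Since $dt'\le CN\,du$, we also have
$$\mathcal H_t(\tilde\psi)\le\mathcal H_t(\psi)+CN^2\cdot N\cdot(m+1)N^{-4}\le\mathcal H_t(\psi)+1 .$$
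By (10) and (11),
$$\mathcal S_t(\tilde\psi)-\mathcal H_t(\tilde\psi)\ge L(n)-C\sqrt{kN}-C_KN/\sqrt\Gamma-o(N).$$

The function $\tilde\psi$ is determined by $\tau$, the vectors $x^j$, and the indices of the cells containing the $u_r(t_j)$. So it belongs to a deterministic family of at most $\exp(C_KN^{3/4}\log N)$ functions. For each fixed $\varphi$ in this family, $\exp(\mathcal S_t(\varphi)-\mathcal H_t(\varphi))$ is a mean-one martingale in $t$.

Apply Doob's maximal inequality and a union bound. Since $\Gamma$ is arbitrary, the proposition follows. ∎

Fix $\theta\in(0,1)$ with $C_*\sqrt\theta\le a/4$. Sum Proposition 5 over the vectors with $|n|=\lfloor N\rfloor$. For each $K$ and all large $N$, we obtain
$$P_X\Big(\sup_{t\le KN}|n(t)|>N\Big)\le e^{-aN/2}\quad\text{whenever $X$ has at most $\theta N$ jobs.}\tag{12}$$

### Passing to stationarity

Take the stationary process on the whole time axis, which exists by Theorem 1. Put $\bar\pi(x)=P(|n(0)|>x)$.

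**Lemma 6.** *For all $A\ge1$ and $B,\epsilon>0$ there is $K$ such that, for large $N$,*
$$P\big(|n(t)|>\epsilon N\text{ for all }t\in[0,KN]\big)\le3\bar\pi(AN)+e^{-BN}.$$

*Proof.* By the maximal ergodic theorem, the following holds outside an event of probability at most $3\bar\pi(AN)$: we have $|n(0)|\le AN$, and $|n|\le AN$ on at least half of every interval $[-s,0]$.

Put $A_1=\max(A/\theta,\,2(B+1)/a)$. By (12), outside a further event of probability at most $e^{-(B+1)N}$, we have $|n|\le A_1N$ on $[0,KN]$. Work on the remaining event.

Speeds are at least $c/|n|$. So a job of size $s$ that is present at a time $t\in[0,KN]$ arrived after $t-CA_1Ns$. On each unit subinterval of $[0,KN]$, the count $b(t)$ is therefore bounded by a Poisson variable with mean
$$\sum_r\lambda_r\int_{s>M}(CA_1Ns+1)\,G_r(ds).$$
Since sizes have finite mean, this is an arbitrarily small multiple of $N$ when $M$ is large. Recall that $P(\mathrm{Poisson}(\mu)\ge x)\le(e\mu/x)^x$. We can thus fix $M$, independently of $K$, so that $b\le\delta\epsilon N/4$ on $[0,KN]$ outside an event of probability at most $(KN+1)e^{-(B+1)N}$.

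Suppose in addition that $|n|>\epsilon N$ on $[0,KN]$. Since $V(0)\le CMA^2N^2$, inequality (6) forces
$$\mathcal M(KN)-\mathcal M(0)\ge\delta\epsilon KN^2/2$$
when $K$ and $N$ are large. Stop $\mathcal M/N$ when $|n|$ first exceeds $A_1N$. The stopped martingale has jumps of size at most $CMA_1$, occurring at rate at most $\lambda$. By Bernstein's inequality, the displayed event has probability at most $e^{-c'KN}$, where $c'>0$ does not depend on $K$. Take $K$ large. ∎

*Proof of the upper bound in Theorem 2.* Apply Lemma 6 with $A=4$, $B=a/2$ and $\epsilon=\theta$. Then apply (12) at the first time $t\ge0$ with $|n(t)|\le\theta N$. For large $N$,
$$\bar\pi(N)=P(|n(KN)|>N)\le3\bar\pi(4N)+2e^{-aN/2}.$$
Theorem 1 gives $\bar\pi(x)\le C/x$, so $3^j\bar\pi(4^jN)\to0$. Iterating the inequality yields $\bar\pi(N)\le Ce^{-aN/2}$.

Now let $N=|n|$ and $\epsilon\le\theta$, and write $\pi(n)=P(n(KN)=n)$. Use Lemma 6. At the first time $t\ge0$ with $|n(t)|\le\epsilon N$, use (12) and Proposition 5, both with $AN$ in place of $N$. This gives
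$$\pi(n)\le3\bar\pi(AN)+e^{-BN}+e^{-aAN/2}+\exp\big(-L(n)+C_*\sqrt{\epsilon A}\,N+o(N)\big).$$
Choose $A$ and $B$ so large that the first three terms are at most $e^{-L(n)}$ for all large $|n|$. Then let $\epsilon\to0$. ∎

## 5. An exact time-reversal identity

Let $P_n$ be the law of the network started with $n_r$ jobs of class $r$, whose residual sizes are independent with densities $\bar G_r/\bar s_r$. In particular, $P_0$ is the law of the network started empty. Define
$$\Theta_t=\sum_{\text{arrivals in }(0,t]}\log\frac{\Lambda_r}{\rho_r}-\sum_{\text{departures in }(0,t]}\log\frac{\Lambda_r}{\rho_r}.$$
In each term, $r$ is the class of the job, and $\Lambda_r$ is evaluated at the count vector that includes the job.

The next lemma extends the classical reversal of processor-sharing queues [8] to allocations that are not reversible. It has the form of a fluctuation relation from statistical mechanics.

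**Lemma 7.** *For Poisson arrivals and any allocation with positive speeds,*
$$P_0(n(t)=n)=E_n\big[e^{\Theta_t};\,n(t)=0\big].$$
*When $n=0$, both sides may be restricted to any event determined by the unordered list of classes and sizes of the arrivals in $(0,t]$.*

*Proof.* Fix the number $k_r$ of class $r$ arrivals, and label the jobs. Under $P_n$, the arrival times $a_i$, the sizes $s_i$ and the initial residual sizes $y_l$ have the measure
$$\frac{e^{-\lambda t}}{\prod_rk_r!}\prod_i\lambda_{r_i}\,\mathrm da_i\,G_{r_i}(\mathrm ds_i)\prod_l\frac{\bar G_{r_l}(y_l)}{\bar s_{r_l}}\,\mathrm dy_l .\tag{13}$$

Suppose the path ends empty, and let $d$ be the vector of all departure times. Read backwards, it is a path of the same network started empty, with arrivals at the times $t-d$. In the reversed path the jobs $i$ complete. The jobs $l$ remain, having received service $y_l$. Every path from $0$ to $n$ arises in this way.

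Integrating out the sizes of the remaining jobs, we find that $P_0$ gives the reversed paths the measure
$$\frac{e^{-\lambda t}}{\prod_rk_r!\,n_r!}\prod_i\lambda_{r_i}\,\mathrm dd_i\,G_{r_i}(\mathrm ds_i)\prod_l\lambda_{r_l}\bar G_{r_l}(y_l)\,\mathrm dd_l .\tag{14}$$

Fix the order of all events. A job's service is the integral of its speed over its stay. Hence $(s,y)=\mathsf Aa+\mathsf Bd$ for constant matrices $\mathsf A$ and $\mathsf B$.

A job's service does not involve departure times later than its own. So $\mathsf B$ is triangular in departure order, and its diagonal entries are the speeds $1/p_r$ at departure. Likewise, the rows of $\mathsf A$ belonging to $s$ form a triangular matrix in arrival order. Its diagonal entries are $-1/p_r$, evaluated at arrival.

For fixed $s$, the map $(a,y)\mapsto d$ is therefore affine and invertible. The absolute value of its Jacobian is
$$\frac{\prod_{\rm departures}p_r}{\prod_{\rm arrivals}p_r}=e^{\Theta_t}\prod_rn_r!\,\rho_r^{-n_r}.$$
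Here we used that, on a path from $n$ to $0$, the counts in the numerators of the $p_r$ cancel except for $\prod_r n_r!$. This change of variables turns (14) into $e^{\Theta_t}$ times (13).

Ties are null under both measures. A Poisson arrival almost surely coincides with no other event. By the invertibility just proved, a tie between two departures, or a departure at time $t$, confines the data to one of finitely many hyperplanes.

Now sum over the orders and over $(k_r)$. The last assertion of the lemma holds because reversal preserves classes and sizes. ∎

For proportional fairness, Lemma 4(iv) gives
$$\Theta_t=L(n(t))-L(n(0))+\Sigma_t,\qquad \Sigma_t=\sum_{\rm arrivals}\chi_r-\sum_{\rm departures}\chi_r .\tag{15}$$
Simultaneous departures are listed by a fixed rule.

Near a face of the orthant, the terms $\chi_r$ need not be small, so $\Sigma_t$ can be of order $t$. The next section shows that this costs nothing on the exponential scale.

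## 6. The lower bound

Fix a large $M$ and delete from the input all jobs larger than $M$. In the following definitions and in Lemma 8, the symbols $\lambda_r$, $G_r$ and $\rho_r$ refer to this truncated network. All residual sizes are at most $M$.

Call a time interval $I$ **$\eta$-typical** if, for all $r$ and all $\sigma\ge0$,
$$\big|\#\{\text{class $r$ arrivals in $I$ of size}>\sigma\}-\lambda_r\bar G_r(\sigma)|I|\big|\le\eta|I| .$$
A union of adjacent $\eta$-typical intervals is $\eta$-typical. By the Glivenko–Cantelli theorem, $(0,t]$ is $\eta$-typical with probability tending to one.

Let $D_t$ count the departures in $(0,t]$, and put
$$W_t^\eta=\exp\big(\Sigma_t+\eta(t+D_t)\big).$$
The number of class $r$ departures from levels $n_r\le1/\eta$ is at most $1/\eta$ plus the number of class $r$ arrivals. Lemma 4(iv) therefore gives, for every $\eta>0$,
$$\Sigma_t+\eta D_t\ge-R/\eta-\#\{\text{arrivals in }(0,t]\}.\tag{16}$$

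Call a state $X$ **$(\eta,T)$-good** if there is an integer $t\in[1,T]$ such that
$$E_X\big[W_t^\eta;\ (0,t]\text{ is }\eta\text{-typical}\big]\ge1 .\tag{17}$$
The least such $t$ is the *block length* of $X$.

**Lemma 8.** *For every $\eta>0$ there is $T$ such that every state is $(\eta,T)$-good.*

*Proof.* We prove the following statement by induction on $k$.

> $(\mathrm H_k)$ For every $\eta>0$ there is $T$ such that every state in which at most $k$ classes have $n_r\le T$ is $(\eta,T)$-good.

The statement $(\mathrm H_{-1})$ is vacuous, and $(\mathrm H_R)$ is the lemma. If $(\mathrm H_k)$ holds with some $T$, it holds with any larger $T$.

Suppose that $(\mathrm H_{k-1})$ holds but $(\mathrm H_k)$ fails for some $\eta$. Then there are states $X^i$ that are not $(\eta,i)$-good and have at most $k$ counts $\le i$. Pass to a subsequence along which the following hold.

* The counts are $(y^0,z^i)$, where $y^0\in\mathbb Z_+^J$ is fixed, $|J|\le k$, and every coordinate of $z^i$ tends to infinity.
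* For every $y\in\mathbb Z_+^J$, the vector $\Lambda_J(y,z^i)$ converges to a limit $\Lambda^\infty(y)$.

By Lemma 4(ii), bounded changes to $z^i$ do not alter these limits. We will find one integer $t$ for which (17) holds at $X^i$ for all large $i$. This is a contradiction.

Let $\mathcal K$ be the closed convex hull of $\{v\in\mathbb R_+^J: v\le\Lambda^\infty(y)\text{ for some }y\}$.

**Case 1: the face is essential, meaning $\rho_J\in\mathcal K$.** This includes $J=\emptyset$.

Fix $\vartheta\in(0,1/2)$ with $2\vartheta\lambda\le\eta/4$. Some finite convex combination of the vectors $\Lambda^\infty(y')$ dominates $(1-\vartheta)\rho_J$. Average Lemma 4(iii) over this combination and let $i\to\infty$. We find that $\Lambda_r^\infty(y)>0$ whenever $y_r>0$. We also find a constant $C'$ such that, with $p_r^\infty(y)=y_r/\Lambda_r^\infty(y)$,
$$(1-\vartheta)\sum_{r:\,y_r>0}\rho_rp_r^\infty(y)\le|y|+C'\qquad\text{for all }y .$$

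Consider the *limit network*, with classes $J$ and allocation $\Lambda^\infty$. Thin its input, keeping each job with probability $1-2\vartheta$. The thinned loads are $\rho'=(1-2\vartheta)\rho_J$. Put $\kappa'^2=(1-\vartheta)/(1-2\vartheta)$ and $f_r(z)=z^2/(2\kappa'\rho_r')$. Then $F(y)\ge|y|-(|y|+C')/\kappa'$, so Proposition 3 applies.

The thinned network is thus regenerative, with exponential idle periods and finite mean cycle length. Started empty, it is empty at time $t$ with probability converging to a positive limit. Its input is $\eta/2$-typical with probability tending to one. Independently, no job is discarded before time $t$ with probability at least $e^{-\eta t/4}$.

Let $\mathcal E_t$ be the event that the unthinned limit network, started empty, is empty at time $t$ and has $\eta/2$-typical input. By Lemma 7 with $n=0$, there is $c'>0$ such that, for large $t$,
$$E\big[e^{\Theta_t^\infty};\mathcal E_t\big]=P(\mathcal E_t)\ge c'e^{-\eta t/4}.\tag{18}$$

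Choose an integer $t_0$ larger than $M|y^0|$ times the maximum of $p^\infty_r(y)$ over $r\in J$ and $y\le y^0$. If $J=\emptyset$, take $t_0=1$. Feed the true network, started at $X^i$, an input with these properties:

* there are no arrivals in $(0,t_0]$;
* on $(t_0,t_0+t]$, the input of the classes in $J$, shifted by $t_0$, lies in $\mathcal E_t$;
* on the same interval, the input of the other classes is $\eta/2$-typical.

For large $t$, such an input makes $(0,t_0+t]$ an $\eta$-typical interval. We claim that, for almost every such input,
$$\liminf_{i\to\infty}W^\eta_{t_0+t}\ge\exp\big(\Theta_t^\infty+\eta t-R/\eta\big).\tag{19}$$

Along a subsequence on which $D_{t_0+t}\to\infty$, the weight tends to infinity, by (16) applied with $\eta/2$. So consider a subsequence on which $D_{t_0+t}$ is bounded.

The counts outside $J$ then stay within a bounded distance of $z^i$, so the speeds in $J$ converge to those of the limit network. For large $i$, the classes in $J$ are empty at time $t_0$. Afterwards their events occur in the same order as in the limit network, which almost surely has no ties. Their contribution to $\Theta$ over $(t_0,t_0+t]$ therefore tends to $\Theta_t^\infty$.

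By Lemma 4(ii), the other classes contribute
$$\sum_{s\notin J}\Delta n_s\,\log\big(\Lambda_s(0,z^i)/\rho_s\big)+o(1),$$
where $\Delta n_s$ is the change in $n_s$ over this interval. By Lemma 4(ii) and (iv), this equals the change in $L$ up to $o(1)$. So, by (15), the change in $\Sigma$ tends to $\Theta_t^\infty$. Applying (16) on $(0,t_0]$ completes the proof of (19).

By Fatou's lemma, (18) and (19), the lower limit in $i$ of the expectation in (17), taken at time $t_0+t$, is at least
$$\tfrac12c'\exp\big(-\lambda t_0-R/\eta+3\eta t/4\big).$$
This exceeds $1$ for large $t$.

**Case 2: the face is inessential, meaning $\rho_J\notin\mathcal K$.**

The set $\mathcal K$ is convex, closed, and closed under decreasing coordinates. So there are a vector $q\ge0$ and $\epsilon>0$ with
$$q\cdot\Lambda^\infty(y)\le q\cdot\rho_J-3\epsilon\qquad\text{for all }y .$$
Choose $\eta'\in(0,\eta/2]$ with $|q|M\eta'\le\epsilon$. In an $\eta'$-typical interval $I$, the $q$-weighted work arriving to $J$ is at least $(q\cdot\rho_J-\epsilon)|I|$.

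Take an integer $T'$ from $(\mathrm H_{k-1})$ for $\eta'$. Make it large enough that $(0,T']$ is $\eta'$-typical with probability at least $1/2$.

Divide time into successive blocks. From an $(\eta',T')$-good state, use its block length. From any other state, use length $T'$ and call the block *bad*. By (16), the expectation in (17) for a bad block, with parameter $\eta'$, is at least some constant $c_1\in(0,1)$.

Fix a large integer $t$. Let $\zeta\le t$ be the first block end that is at least $t-T'$. Let $\nu$ be the number of bad blocks before $\zeta$, and let $\mathcal G$ be the event that all blocks before $\zeta$ are $\eta'$-typical. The weights multiply over blocks, so the Markov property gives
$$E_{X^i}\big[W_\zeta^{\eta'}c_1^{-\nu};\mathcal G\big]\ge1 .\tag{20}$$

Put $\nu_0=1+|q|MT'/\epsilon$, which does not depend on $t$. We claim that, for large $i$,
$$c_1^{-\nu}\le c_1^{-\nu_0}e^{\eta'D_\zeta}\qquad\text{on }\mathcal G.\tag{21}$$
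This is clear if $\eta'D_\zeta\ge t\log(1/c_1)$, because $\nu\le t$.

Otherwise, the number of events before $\zeta$ is bounded independently of $i$. For large $i$, the counts outside $J$ then stay above $T'$, and $q\cdot\Lambda_J\le q\cdot\rho_J-2\epsilon$ throughout. So at a block boundary $u$, the $q$-weighted workload of $J$ is at least $\epsilon u$.

At the start of a bad block, at least $k$ counts are at most $T'$, by $(\mathrm H_{k-1})$. Since $|J|\le k$, all counts in $J$ are then at most $T'$. The weighted workload is therefore at most $|q|MT'$. Blocks start at distinct integers, so $\nu\le\nu_0$. This proves (21).

Since $2\eta'\le\eta$, (20) and (21) give
$$E_{X^i}[W_\zeta^\eta;\mathcal G]\ge c_1^{\nu_0}e^{\eta'(t-T')}.$$
Now require that there be no arrivals in $(\zeta,t]$. By (16), this multiplies the lower bound by at least $e^{-\lambda T'-R/\eta}$. If $t$ was chosen large enough, the result exceeds $1$ and $(0,t]$ is $\eta$-typical. So (17) holds for all large $i$.

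Both cases give a contradiction, which completes the induction. ∎

*Proof of the lower bound in Theorem 2.* Fix a small $\eta>0$ and take $T$ from Lemma 8. Start the truncated network with law $P_n$, and put $N=|n|$. Divide time into successive blocks, each having the block length of its initial state.

*Typical blocks drain the network.* Inequality (6) holds with $b=0$. Consider an $\eta$-typical block $I=(u_0,u_1]$.

Within $I$, the function $Z_r$ changes in $L^1$ by at most the work that arrives plus the work that is served. This is bounded by a constant depending on $M$ and $T$. So, with bounded error, we may freeze $Z_r$ at time $u_1$ in the jumps (5) and in their compensator. Typicality then gives
$$\mathcal M(u_1)-\mathcal M(u_0)\le C\eta M|I|\,|n(u_1)|+C_{M,T}.$$
Also $|n(u)|\ge|n(u_1)|-C_{M,T}$ on $I$, because the number of arrivals in $I$ is bounded.

Take $\eta$ so small that $C\eta M\le\delta/4$. By (6), there is $\ell=\ell(M,T)$ such that
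$$V(u_0)\ge V(u_1)+\tfrac12\delta|I|\,|n(u_1)|\qquad\text{whenever }|n(u_1)|>\ell .$$
Recall that $V(u_1)\le CM|n(u_1)|^2$. After increasing $\ell$, it follows that
$$\sqrt{V(u_0)}-\sqrt{V(u_1)}\ge c|I|/\sqrt M .$$
Initially $\sqrt V\le C\sqrt M\,N$. So if all blocks are typical and $N$ is large, a block end $\zeta$ with $|n(\zeta)|\le\ell$ occurs by time $CMN$. On this event $D_\zeta\le CMN$ as well. These constants $C$ depend on neither $M$ nor $\eta$.

*The weight of the draining paths.* Iterate (17) up to the first such $\zeta$, stopping earlier if a block is not typical. The expectation of $W^\eta_\zeta$ on the event that all blocks are typical is at least $1$. Hence
$$E_n\big[e^{\Sigma_\zeta};\ \text{all blocks before $\zeta$ are typical}\big]\ge e^{-C\eta MN}.$$
After $\zeta$, a period of fixed integer length without arrivals empties the network and lowers $\Sigma$ by at most $\ell$. There are $O(MN)$ possible values of $\zeta$. So for some deterministic $t\le CMN$,
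$$E_n\big[e^{\Sigma_t};\,n(t)=0\big]\ge e^{-C\eta MN-o(N)} .$$

*Reversal.* Return to the original notation, and write $\rho_r^M$ for the truncated loads. By Lemma 7 and (15), the truncated network started empty has counts $n$ at time $t$ with probability at least
$$\exp\Big(-L(n)-\sum_rn_r\log(\rho_r/\rho_r^M)-C\eta MN-o(N)\Big).$$
Independently of the truncated input, the original network receives no job larger than $M$ in $(0,t]$ with probability $\exp(-t\sum_r\lambda_r\bar G_r(M))$. By stationarity, $\pi(n)\ge\pi(0)P_0(n(t)=n)$, and $\pi(0)>0$. Therefore
$$\liminf_{|n|\to\infty}\frac{\log\pi(n)+L(n)}{|n|}\ge-\max_r\log\frac{\rho_r}{\rho_r^M}-C\eta M-CM\sum_r\lambda_r\bar G_r(M).$$

Let $\eta\to0$ and then $M\to\infty$. Since sizes have finite mean, $\rho_r^M\to\rho_r$ and $M\bar G_r(M)\to0$. So the right side tends to zero. Together with Section 4, this proves Theorem 2. ∎
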